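\documentclass[11pt, a4paper]{amsart}

\usepackage{amssymb, amsmath, geometry, mathtools}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\wL}{\omega_{\mathcal L}}
\newcommand{\wQ}{\omega_{\mathcal Q}}
\newcommand{\LVQ}{LV_{\mathcal Q}}
\newcommand{\LVNS}{LV_{\mathcal{NS}}}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title[Bell violations with given inputs and outputs]{Quantum Bell violations with a given number of inputs and outputs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quantum violation of a bipartite Bell inequality with $N$ inputs and $K$ outputs is $O(N^{1/2}K^{1/4})$, and $O((NK)^{1/3})$ in the case of games. With $n$ inputs and $n$ outputs, quantum violations are therefore polynomially smaller than non-signalling ones. This gives a negative answer to a question of Buhrman, Regev, Scarpa and de Wolf. In the same scenario we construct violations of order $n^{7/12}$, up to logarithmic factors, improving on the exponent $1/2$ of Junge and Palazuelos.
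\end{abstract}

\maketitle

\section{Introduction}

Two distant observers who measure an entangled state can obtain statistics that no local hidden variable model explains. Since Bell's discovery of this phenomenon \cite{Bell}, a basic problem has been to decide how far from classical such statistics can be in an experiment of a given size, and whether a theory constrained only by the impossibility of signalling could go further.

Suppose that Alice and Bob receive inputs $x,y\in[N]=\{1,\dots,N\}$ and produce outputs $a,b\in[K]$. The experiment is described by the \emph{probability distribution} $P=(P(a,b|x,y))\in\R^{N^2K^2}$. We write $P\in\mathcal{NS}$ if $P$ is \emph{non-signalling}, that is, if the marginal $P(a|x)=\sum_bP(a,b|x,y)$ does not depend on $y$ and the marginal $P(b|y)=\sum_aP(a,b|x,y)$ does not depend on $x$. The set $\mathcal L$ of \emph{classical} distributions is the convex hull of those in which $a$ is a function of $x$ and $b$ is a function of $y$. The set $\mathcal Q$ of \emph{quantum} distributions consists of those of the form
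$$P(a,b|x,y)=\langle\psi|E_x^a\otimes F_y^b|\psi\rangle,$$
where $|\psi\rangle$ is a unit vector in a tensor product of two Hilbert spaces of arbitrary dimension, and $(E_x^a)_a$, $(F_y^b)_b$ are POVMs on the two factors. One has $\mathcal L\subset\mathcal Q\subset\mathcal{NS}$.

A tensor $M\in\R^{N^2K^2}$, or \emph{Bell inequality}, acts by $\langle M,P\rangle=\sum_{x,y,a,b}M_{x,y}^{a,b}P(a,b|x,y)$. For $\mathcal A\in\{\mathcal L,\mathcal Q,\mathcal{NS}\}$ we put
$$\omega_{\mathcal A}(M)=\sup_{P\in\mathcal A}|\langle M,P\rangle|\hspace{0.4cm}\text{and}\hspace{0.4cm}LV_{\mathcal A}(N,K)=\sup_{M:\ \wL(M)\neq0}\frac{\omega_{\mathcal A}(M)}{\wL(M)}.$$
Tensors with non-negative coefficients account for the winning probabilities of two-prover one-round games. General tensors also account for their biases.

The known upper bound on quantum violations is
\begin{align}\label{known upper}
\LVQ(N,K)=O(\min\{N,K\}),
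\end{align}
see \cite{JP,PV}. Junge and Palazuelos \cite{JP} proved that $\LVQ(n,n)=\Omega(\sqrt n/\log n)$, and Regev \cite{Regev} gave an elementary proof of this estimate. Buhrman, Regev, Scarpa and de Wolf \cite{BRSW} showed that the Khot--Vishnoi game \cite{KV} has violation $\Omega(n/\log^2n)$ with $n$ outputs, but with exponentially many inputs. They asked whether a near-linear violation is possible when the numbers of inputs and outputs are both linear. A step in this direction was taken by Junge, Oikhberg and Palazuelos \cite{JOP}, who obtained the violation $\Omega(n/\log^2n)$ with about $n^8$ inputs.

For non-signalling distributions the corresponding question was settled by Amr, Palazuelos and Villanueva \cite{APV}, who proved that
\begin{align}\label{NS bounds}
c\,\frac{n}{\log n}\leq\LVNS(n,n)\leq Cn,
\end{align}
the lower bound being attained by games. (Throughout, $c$ and $C$ denote positive universal constants, which may change from line to line.) Comparing this with (\ref{known upper}), they considered it very plausible that the largest quantum violation is comparable to the largest non-signalling one.

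We will show that, for a given number of inputs and outputs, this is not the case. We begin with games.

\begin{theorem}\label{thm: games}
Every tensor $G\in\R^{N^2K^2}$ with non-negative coefficients satisfies
$$\wQ(G)\leq\big(1+2(NK)^{1/3}\big)\,\wL(G).$$
\end{theorem}

The exponent $1/3$ has a precedent in the approximation algorithms for the densest subgraph problem \cite{FKP} and for label cover \cite{CHK}. Our proof shares with them the balancing of a bound for small degrees against a count of paths of length two. Those algorithms are compared with the best classical solution, whereas here the comparison is with an entangled strategy.

An estimate for games does not control $\LVQ$, because cancellations between coefficients can make the classical value much smaller. The examples of \cite{JP} are of this kind. Our main upper bound covers all tensors.

\begin{theorem}\label{thm: upper}
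For all natural numbers $N$ and $K$,
$$\LVQ(N,K)\leq C\,N^{1/2}K^{1/4}.$$
\end{theorem}

In particular, $\LVQ(n,n)=O(n^{3/4})$, whatever the amount of entanglement, so the question of \cite{BRSW} has a negative answer. Together with (\ref{NS bounds}), the theorem gives
$$\frac{\LVNS(n,n)}{\LVQ(n,n)}\geq c\,\frac{n^{1/4}}{\log n}.$$
It also shows that the two bounds in (\ref{known upper}) cannot be attained together. A violation of order $N$ requires $\Omega(N^2)$ outputs, and a violation of order $K^{1-o(1)}$ requires $K^{3/2-o(1)}$ inputs.

One might now suspect that the true order of $\LVQ(n,n)$ is $\sqrt n$. Our last result shows that this is not the case either.

\begin{theorem}\label{thm: lower}
Let $N,K\geq2$. If $\sqrt N\leq K\leq N^2$, then
$$\LVQ(N,K)\geq c\,\frac{N^{5/12}K^{1/6}}{\log^5N}.$$
If $K\leq\sqrt N$, then $\LVQ(N,K)\geq cK/\log^2K$.
\end{theorem}

The second statement reduces the number of inputs in \cite{JOP} to $n^2$. In view of (\ref{known upper}), it determines $\LVQ(N,K)$ up to a factor $\log^2K$ whenever $N\geq K^2$. The first statement and Theorem \ref{thm: upper} give
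$$c\,\frac{n^{7/12}}{\log^5n}\leq\LVQ(n,n)\leq C\,n^{3/4}.$$
To our knowledge, neither of the exponents $1/2$ and $1$ of \cite{JP} had been improved before. We do not determine the exact exponent.

The upper bounds rest on one feature of quantum strategies which non-signalling ones lack: they provide a positive semidefinite family of joint distributions for \emph{two inputs of the same player}. The lower bound starts from a game over a field of characteristic two, which entangled players always win and whose classical value we bound by the polynomial method. We compress the outputs of this game at random, and then combine it with a random tensor with signed coefficients.

\

The paper is structured as follows. Section \ref{Sec: Prelim} fixes the notation and collects some standard facts. In Section \ref{Sec: Games} we study non-negative tensors and prove Theorem \ref{thm: games}. In Section \ref{Sec: General} we pass to general tensors and prove Theorem \ref{thm: upper}. The game in characteristic two is constructed in Section \ref{Sec: Char2}, and it is used in Section \ref{Sec: Lower} to prove Theorem \ref{thm: lower}.

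\section{Preliminaries}\label{Sec: Prelim}

Logarithms are natural. We write $|M|$ for the entrywise absolute value of a tensor and $\circ$ for the entrywise product. The space $\ell_\infty^N(\ell_1^K)$ is $\R^{NK}$ with the norm $\|\alpha\|=\max_x\sum_a|\alpha_x(a)|$. The norm of $M$ in $\ell_1^N(\ell_\infty^K)\otimes_\epsilon\ell_1^N(\ell_\infty^K)$ is
\begin{align}\label{eps norm}
\|M\|_\epsilon=\sup_{\|\alpha\|,\|\beta\|\leq1}|\langle M,\alpha\otimes\beta\rangle|=\max\Big|\sum_{x,y}\varepsilon_x\delta_yM_{x,y}^{a(x),b(y)}\Big|,
\end{align}
where the maximum runs over all signs $\varepsilon_x,\delta_y$ and all functions $a,b:[N]\to[K]$. Thus $\wL(M)\leq\|M\|_\epsilon$, with equality when $M$ is non-negative.

The quantity $\LVQ(N,K)$ is at least $1$, and it is non-decreasing in both variables. Indeed, a new input can be given zero coefficients, and a new output can be given the coefficients of an old one.

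The following comparison between $\wL$ and the $\epsilon$ norm is essentially contained in \cite{JP}.

\begin{lemma}\label{lemma: eps}
For every $M\in\R^{N^2K^2}$ there is $M'\in\R^{N^2K^2}$ such that $\|M'\|_\epsilon\leq9\,\wL(M)$ and $\langle M',P\rangle=\langle M,P\rangle$ for every $P\in\mathcal{NS}$.
\end{lemma}

\begin{proof}
For $\alpha\in\R^{NK}$ let $m_x(\alpha)=\sum_a\alpha_x(a)$, and let $\Pi\alpha$ be obtained by adding $m_1(\alpha)-m_x(\alpha)$ to the entry $\alpha_x(K)$, for each $x$. Define $M'$ by $\langle M',R\rangle=\langle M,(\Pi\otimes\Pi)R\rangle$. The non-signalling conditions imply that $(\Pi\otimes\Pi)P=P$ for $P\in\mathcal{NS}$.

Let $\|\alpha\|\leq1$ and $m=m_1(\alpha)$. Each vector $(\Pi\alpha)_x$ has sum $m$ and $\ell_1$ norm at most $3$. Hence the masses of its positive and negative parts fall short of $(3+m)/2$ and $(3-m)/2$, respectively, by the same non-negative amount. Adding this amount to one fixed coordinate of both parts, we get
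$$\Pi\alpha=\frac{3+m}2\,p-\frac{3-m}2\,p',$$
where all $p_x$ and $p'_x$ are probability vectors. We decompose $\Pi\beta$ in the same way, and obtain $|\langle M,\Pi\alpha\otimes\Pi\beta\rangle|\leq9\,\wL(M)$.
\end{proof}

The next lemma says that quantum distributions are feasible for the semidefinite relaxation of Feige and Lov\'asz \cite{FL}. This is known, see Sikora and Varvitsiotis \cite{SV}. We include the short proof, which works in any dimension.

\begin{lemma}\label{lemma: vectors}
Let $P\in\mathcal Q$. There are vectors $e_x^a$, $f_y^b$ and a unit vector $\xi$ in a real Hilbert space, any two of which have non-negative inner product, such that
$$P(a,b|x,y)=\langle e_x^a,f_y^b\rangle\hspace{0.4cm}\text{and}\hspace{0.4cm}\sum_{a'}e_x^{a'}=\sum_{b'}f_y^{b'}=\xi\hspace{0.4cm}\text{for all }x,y,a,b.$$
\end{lemma}

\begin{proof}
Take a Schmidt decomposition $|\psi\rangle=\sum_i\lambda_i|i\rangle|i\rangle$ and compress the POVMs to the closed spans of the Schmidt vectors. Let $\Lambda$ be the diagonal operator with entries $\lambda_i$. In the real Hilbert space of self-adjoint Hilbert--Schmidt operators, set
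$$\xi=\Lambda,\qquad e_x^a=\Lambda^{1/2}E_x^a\Lambda^{1/2},\qquad f_y^b=\Lambda^{1/2}(F_y^b)^T\Lambda^{1/2}.$$
These operators lie between $0$ and $\Lambda$, so they are Hilbert--Schmidt and their inner products are non-negative. They have the required sums, and
$$\operatorname{tr}(e_x^af_y^b)=\sum_{i,j}\lambda_i\lambda_j(E_x^a)_{ij}(F_y^b)_{ij}=P(a,b|x,y).$$
\end{proof}

Finally, we need two facts about independent uniform signs $\delta_i$. The first is the Khintchine inequality \cite{Haagerup}: for real numbers $t_i$,
\begin{align}\label{Khintchine}
\Big(\sum_it_i^2\Big)^{1/2}\leq\sqrt2\ \E\Big|\sum_i\delta_it_i\Big|.
\end{align}
The second is the hypercontractive inequality \cite[Theorem 9.21]{ODonnell}: a real polynomial $f$ of degree at most two in the $\delta_i$ satisfies $\|f\|_p\leq(p-1)\|f\|_2$ for $p\geq2$. We will use it in the following form.

\begin{lemma}\label{lemma: chaos}
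Let $f_1,\dots,f_n$, with $n\leq m$, be independent random variables. Assume that each $f_i$ is a real polynomial of degree at most two in independent uniform signs, with $\|f_i\|_2\leq1$. Then, for every $T>0$,
$$\mathbb P\Big[\sum_i|f_i|>6(m+T)\Big]\leq e^{-T}.$$
\end{lemma}

\begin{proof}
For every integer $p\geq1$ we have $\E|f_i|^p\leq p^p\leq e^pp!$. Therefore $\E\exp(|f_i|/6)\leq\sum_{p\geq0}(e/6)^p\leq2$. By Markov's inequality, the probability is at most $2^me^{-m-T}$.
\end{proof}

\section{The quantum value of non-negative tensors}\label{Sec: Games}

In this section we fix $P\in\mathcal Q$ and vectors as in Lemma \ref{lemma: vectors}. Note that $\langle e_x^a,\xi\rangle=P(a|x)$. For a non-negative tensor $G\in\R^{N^2K^2}$ we define
$$T_y^b(G)=\sum_{x,a}G_{x,y}^{a,b}\,e_x^a\hspace{0.4cm}\text{and}\hspace{0.4cm}\rho(G)=\sum_x\max_{a,y}\sum_bG_{x,y}^{a,b}.$$
Both upper bounds rely on the following lemma.

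\begin{lemma}\label{lemma: key}
If $G,H\in\R^{N^2K^2}$ have non-negative entries, then
\begin{align}
\langle G,P\rangle^2&\leq N\sum_{y,b}\|T_y^b(G)\|^2,\label{key1}\\
\sum_{y,b}\langle T_y^b(H),T_y^b(G)\rangle&\leq\rho(H)\,\wL(G).\label{key2}
\end{align}
\end{lemma}

\begin{proof}
Since all inner products are non-negative, $\sum_b\|f_y^b\|^2\leq\|\sum_bf_y^b\|^2=1$ for every $y$. Thus (\ref{key1}) follows by applying the Cauchy--Schwarz inequality to $\langle G,P\rangle=\sum_{y,b}\langle T_y^b(G),f_y^b\rangle$.

To prove (\ref{key2}), fix $x$ and $a$, and define $\alpha,\beta\in\ell_\infty^N(\ell_1^K)$ by
$$\alpha_{x'}(a')=\langle e_x^a,e_{x'}^{a'}\rangle,\qquad\beta_y(b)=H_{x,y}^{a,b}.$$
The entries of $\alpha$ are non-negative, so $\|\alpha\|=\langle e_x^a,\xi\rangle=P(a|x)$. As $\|G\|_\epsilon=\wL(G)$, we get
$$\sum_{y,b}H_{x,y}^{a,b}\langle e_x^a,T_y^b(G)\rangle=\langle G,\alpha\otimes\beta\rangle\leq\wL(G)\,P(a|x)\max_y\sum_bH_{x,y}^{a,b}.$$
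It remains to sum over $a$ and $x$.
\end{proof}

The next lemma handles tensors in which each output of Alice interacts with few inputs of Bob. It only uses that $P$ is non-signalling.

\begin{lemma}\label{lemma: degree}
Let $G$ be a non-negative tensor and let $D>0$. Suppose that for every $x,a$ there is a set $Y_{x,a}\subset[N]$, with $|Y_{x,a}|\leq D$, such that $G_{x,y}^{a,b}=0$ whenever $y\notin Y_{x,a}$. Then $\langle G,P\rangle\leq(1+D)\,\wL(G)$.
\end{lemma}

\begin{proof}
We describe a classical strategy with shared randomness. Independently for each $y$, sample $b(y)$ from Bob's marginal $P(\cdot|y)$. Then, for each $x$, sample $a(x,y)$ from $P(\cdot,\cdot|x,y)$ conditioned on Bob's output being $b(y)$. For fixed $x$, the pairs $(a(x,y),b(y))$, $y\in[N]$, are independent and have laws $P(\cdot,\cdot|x,y)$. Let
$$S_x=\{y:\ y\in Y_{x,a(x,y)}\},\hspace{0.4cm}\text{so that}\hspace{0.4cm}\E|S_x|=\sum_aP(a|x)\,|Y_{x,a}|\leq D.$$
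On input $y$, Bob answers $b(y)$. On input $x$, Alice chooses $y'\in S_x$ uniformly and answers $a(x,y')$. If $S_x$ is empty she answers $1$. Call $P'\in\mathcal L$ the resulting distribution.

Let $y\in Y_{x,a}$. The set $S_x\setminus\{y\}$ is independent of $(a(x,y),b(y))$, so Jensen's inequality gives
$$P'(a,b|x,y)\geq P(a,b|x,y)\ \E\,\frac1{1+|S_x\setminus\{y\}|}\geq\frac{P(a,b|x,y)}{1+D}.$$
Hence $\langle G,P\rangle\leq(1+D)\langle G,P'\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: games}]
We may assume that $\wL(G)=1$. Let $w_x=\max_a\sum_{y,b}G_{x,y}^{a,b}$. If Bob answers uniformly at random and Alice chooses an output attaining $w_x$, their value is $K^{-1}\sum_xw_x$. Therefore $\sum_xw_x\leq K$.

Let $D=(NK)^{1/3}$ and
$$Y_{x,a}=\Big\{y:\ \sum_bG_{x,y}^{a,b}>w_x/D\Big\}.$$
Then $|Y_{x,a}|\leq D$. Write $G=G_1+G_2$, where $G_1$ keeps the entries with $y\in Y_{x,a}$ and $G_2$ keeps the others. Both tensors have classical value at most $1$. Lemma \ref{lemma: degree} gives $\langle G_1,P\rangle\leq1+D$. Moreover, $\rho(G_2)\leq\sum_xw_x/D\leq K/D$. Lemma \ref{lemma: key}, with both tensors equal to $G_2$, then gives $\langle G_2,P\rangle\leq\sqrt{NK/D}=D$.
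\end{proof}

For general Bell inequalities we will need a second estimate, which involves the squares of the coefficients.

\begin{proposition}\label{prop: squares}
Every non-negative tensor $G\in\R^{N^2K^2}$ satisfies
$$\wQ(G)\leq2NK^{1/4}\,\wL(G\circ G)^{1/2}.$$
\end{proposition}

\begin{proof}
Let $H_{x,y}^{a,b}=1$ if $P(a,b|x,y)>K^{-1/2}P(a|x)$, and $H_{x,y}^{a,b}=0$ otherwise. For fixed $x,a,y$, the first case occurs for at most $\sqrt K$ values of $b$. Hence $\rho(H)\leq N\sqrt K$. Write $G=G_1+G_2$ with $G_1=G\circ H$.

The entries of $P$ add up to $N^2$, so by the Cauchy--Schwarz inequality
$$\langle G_2,P\rangle^2\leq N^2\langle G_2\circ G_2,P\rangle\leq N^2\sqrt K\sum_{x,y,a,b}(G_{x,y}^{a,b})^2\,\frac{P(a|x)}K\leq N^2\sqrt K\,\wL(G\circ G).$$
In the last step we used that $(P(a|x)/K)_{x,y,a,b}$ is a classical distribution.

To treat $G_1$, abbreviate $i=(x,a)$, $j=(x',a')$ and $k=(y,b)$. Since $H$ takes values in $\{0,1\}$,
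$$(G_1)_{ik}(G_1)_{jk}=(H_{ik}G_{jk})(H_{jk}G_{ik})\leq\tfrac12\big(H_{ik}G_{jk}^2+H_{jk}G_{ik}^2\big).$$
Multiply by $\langle e_i,e_j\rangle\geq0$ and sum over $i,j,k$. Using (\ref{key2}), we obtain
$$\sum_{y,b}\|T_y^b(G_1)\|^2\leq\sum_{y,b}\langle T_y^b(H),T_y^b(G\circ G)\rangle\leq N\sqrt K\,\wL(G\circ G).$$
By (\ref{key1}), $\langle G_1,P\rangle^2\leq N^2\sqrt K\,\wL(G\circ G)$ as well. Adding the bounds for $G_1$ and $G_2$ finishes the proof, since $P\in\mathcal Q$ was arbitrary.
\end{proof}

\section{Upper bounds for general Bell inequalities}\label{Sec: General}

Let $\|M\|_\epsilon\leq1$. If we knew that $\wL(M\circ M)=O(1/N)$, Theorem \ref{thm: upper} would follow by applying Proposition \ref{prop: squares} to $|M|$. This estimate fails for a tensor with a single entry equal to one. We show that it becomes true once a small proportion of the inputs is discarded. The point is that the discarded set does not depend on the classical strategy.

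\begin{definition}
A partial assignment consists of two sets $X,Y\subset[N]$ and two functions $a:X\to[K]$, $b:Y\to[K]$. Its size is $|X|+|Y|$. Given a tensor $M$, the matrix of the partial assignment is $\big(M_{x,y}^{a(x),b(y)}\big)_{x\in X,y\in Y}$.
\end{definition}

\begin{lemma}\label{lemma: core}
Let $M\in\R^{N^2K^2}$ satisfy $\|M\|_\epsilon\leq1$, and let $\tau>0$. There are sets $X_0,Y_0\subset[N]$, with $|X_0|+|Y_0|\leq2\sqrt2/\tau$, such that the tensor
$$G_{x,y}^{a,b}=\begin{cases}|M_{x,y}^{a,b}|&\text{if }x\notin X_0\text{ and }y\notin Y_0,\\0&\text{otherwise,}\end{cases}$$
satisfies $\wL(G\circ G)\leq2N\tau^2$.
\end{lemma}

\begin{proof}
Call a partial assignment \emph{heavy} if every row and every column of its matrix has Euclidean norm at least $\tau$. Here a row or column without entries has norm zero, and the assignment of size zero is heavy. Choose a heavy assignment $(X_0,Y_0,a_0,b_0)$ of maximal size. By (\ref{Khintchine}) and (\ref{eps norm}),
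$$\tau|X_0|\leq\sum_{x\in X_0}\Big(\sum_{y\in Y_0}\big|M_{x,y}^{a_0(x),b_0(y)}\big|^2\Big)^{1/2}\leq\sqrt2\ \E\sum_{x\in X_0}\Big|\sum_{y\in Y_0}\delta_yM_{x,y}^{a_0(x),b_0(y)}\Big|\leq\sqrt2.$$
In the same way, $\tau|Y_0|\leq\sqrt2$.

The union of two heavy assignments with disjoint domains is heavy. By maximality, no assignment of positive size whose domains avoid $X_0$ and $Y_0$ is heavy. Now take any functions $a,b:[N]\to[K]$ and restrict them to the complements of $X_0$ and $Y_0$. The matrix of this assignment has a row or a column of norm less than $\tau$. Delete the corresponding input and repeat the argument. After at most $2N$ steps nothing is left, so the squares of the entries of the matrix add up to at most $2N\tau^2$. This sum is the value of $G\circ G$ on the deterministic strategy $(a,b)$.
\end{proof}

It remains to make sure that the discarded inputs do not carry most of the quantum value. We do so by first splitting the inputs that contribute too much.

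\begin{proof}[Proof of Theorem \ref{thm: upper}]
By Lemma \ref{lemma: eps}, it suffices to show that, if $\|M\|_\epsilon\leq1$ and $P\in\mathcal Q$, then
$$\Gamma:=\langle|M|,P\rangle\leq64\sqrt2\,N^{1/2}K^{1/4}.$$
Assume that $\Gamma>0$, and let $\Gamma_x=\sum_{y,a,b}|M_{x,y}^{a,b}|P(a,b|x,y)$ be the contribution of Alice's input $x$. Since $\sum_x(\lfloor N\Gamma_x/\Gamma\rfloor+1)\leq2N$, there are positive integers $n_x\geq N\Gamma_x/\Gamma$ with $\sum_xn_x=2N$. Choose integers $m_y$ for Bob in the same way.

Consider the scenario with $2N$ inputs per player, labelled $(x,i)$ with $i\in[n_x]$ and $(y,j)$ with $j\in[m_y]$. Define
$$\widetilde M_{(x,i),(y,j)}^{a,b}=\frac{M_{x,y}^{a,b}}{n_xm_y},\qquad\widetilde P\big(a,b|(x,i),(y,j)\big)=P(a,b|x,y).$$
The distribution $\widetilde P$ is quantum. Averaging an element of the unit ball of $\ell_\infty^{2N}(\ell_1^K)$ over the copies of each input gives an element of the unit ball of $\ell_\infty^N(\ell_1^K)$, so $\|\widetilde M\|_\epsilon\leq1$. Moreover, $\langle|\widetilde M|,\widetilde P\rangle=\Gamma$, and each input of either player now contributes at most $\Gamma/N$ to this sum.

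Apply Lemma \ref{lemma: core} to $\widetilde M$ with $\tau=4\sqrt2/N$. At most $N/2$ inputs are discarded in total, so the resulting tensor $G$ satisfies
$$\langle G,\widetilde P\rangle\geq\frac\Gamma2\hspace{0.4cm}\text{and}\hspace{0.4cm}\wL(G\circ G)\leq4N\tau^2=\frac{128}N.$$
Proposition \ref{prop: squares}, with $2N$ inputs, yields $\Gamma/2\leq4NK^{1/4}\sqrt{128/N}$. This is the required bound.
\end{proof}

\begin{remark}
The only property of $P$ used in the last two sections is the existence of the vectors of Lemma \ref{lemma: vectors}. Hence Theorems \ref{thm: games} and \ref{thm: upper} also hold when the quantum value is replaced by the value of the Feige--Lov\'asz relaxation.
\end{remark}

\section{A game in characteristic two}\label{Sec: Char2}

By a \emph{uniform game} we mean a tensor $V\in\{0,1\}^{N^2K^2}$. The referee chooses $(x,y)$ uniformly, and the players win if $V_{x,y}^{a,b}=1$. We write $\val(V)=\wL(V)/N^2$ for the best classical winning probability. We say that $V$ is \emph{perfect} if some quantum distribution wins with probability one. The goal of this section is the following result.

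\begin{proposition}\label{prop: game}
Let $q\geq16$ be a power of $16$. There is a perfect uniform game $V$ with $q$ inputs and $q^{7/4}$ outputs such that
$$\val(V)\leq C\,\frac{\log^3q}{\sqrt q}.$$
\end{proposition}

We first consider an explicit game $W_q$ with $q^2$ outputs, defined whenever $q$ is a power of two. The inputs are $x,y\in\F_q$, the outputs are pairs $a=(a_0,a_1)$ and $b=(b_0,b_1)$ in $\F_q^2$, and the players win if
\begin{align}\label{predicate}
a_0+a_1y^2=b_0+b_1x^2+xy.
\end{align}
This is a large-alphabet relative of the magic square game \cite{Mermin}. Alice fills a row of a $q\times q$ table, Bob fills a column, and they must agree on the common cell. If one imposes $a_1=b_1=0$, one recovers the game $\mathrm{CHSH}_q$, whose classical value was related to incidence geometry by Bavarian and Shor \cite{BS}.

\

\textbf{Quantum value of $W_q$:}

\begin{lemma}\label{lemma: perfect}
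The game $W_q$ is perfect.
\end{lemma}

\begin{proof}
Let $\chi(z)=(-1)^{\operatorname{Tr}z}$, where $\operatorname{Tr}:\F_q\to\F_2$ is the trace. Then $\chi(z^2)=\chi(z)$, and $\sum_s\chi(zs)=0$ for $z\neq0$. Define real functions of $(s,t)\in\F_q^2$ by
$$\varphi_{x,a}(s,t)=q^{-1}\chi(x^2st+a_0s+a_1t),\qquad\eta_{y,b}(s,t)=q^{-1/2}\chi(b_0s)\,\mathbf 1_{\{t=y^2s+b_1\}}.$$
By orthogonality of characters, $(\varphi_{x,a})_a$ and $(\eta_{y,b})_b$ are orthonormal bases for all $x$ and $y$. Since they are real, measuring the maximally entangled state of local dimension $q^2$ in these bases gives $P(a,b|x,y)=q^{-2}\langle\varphi_{x,a},\eta_{y,b}\rangle^2$. Substituting $t=y^2s+b_1$ and using $\chi(x^2y^2s^2)=\chi(xys)$, we find
$$\langle\varphi_{x,a},\eta_{y,b}\rangle=q^{-3/2}\chi(a_1b_1)\sum_s\chi\big(s(xy+b_1x^2+a_0+a_1y^2+b_0)\big).$$
This vanishes unless (\ref{predicate}) holds.
\end{proof}

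\textbf{Classical value of $W_q$:}

We represent the outputs of the players by the following curves in $\F_q^3$, which we call $A$-curves and $B$-curves:
$$A_{x,a}=\{(x,y,a_0+a_1y^2):y\in\F_q\},\qquad B_{y,b}=\{(x,y,b_0+b_1x^2+xy):x\in\F_q\}.$$
There are $q^3$ curves of each kind. Every curve has $q$ points, and every point lies on exactly $q$ curves of each kind. Condition (\ref{predicate}) says that $A_{x,a}$ and $B_{y,b}$ meet, and their common point then has first coordinates $(x,y)$. For a family $\mathcal F$ of curves, we denote its union by $U(\mathcal F)$.

The proof of the next lemma follows the polynomial method for joints \cite{GK,KSS,Quilodran}. As in the work of Ellenberg, Solymosi and Zahl on tangencies \cite{ESZ}, all the curves are tangent to a non-integrable field of planes. In our case this happens because the derivative of a square is zero.

\begin{lemma}\label{lemma: incidence}
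If $\mathcal F$ is a family of $A$-curves and $\mathcal G$ is a family of $B$-curves, then
$$|U(\mathcal F)\cap U(\mathcal G)|\leq\sqrt{12}\,\big(|\mathcal F|+|\mathcal G|\big)^{3/2}.$$
\end{lemma}

\begin{proof}
Let $S=U(\mathcal F)\cap U(\mathcal G)$ and $n=|\mathcal F|+|\mathcal G|$. Assume that $S$ is non-empty and fix a real number $0<D<|S|/n$. As long as a curve of the two families contains at least one and at most $D$ of the remaining points of $S$, delete those points. Each curve is used at most once, so we end with a non-empty set $S'\subset S$. Every curve of the two families which meets $S'$ contains more than $D$ points of $S'$.

Give the monomial $x^iy^jz^k$ the weight $i+j+2k$, and give a non-zero polynomial the largest weight of its monomials. Let $R\in\F_q[x,y,z]$ be a non-zero polynomial of minimal weight which vanishes on $S'$. We claim that its weight is larger than $D$.

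Suppose not. Let $A_{x_0,a}\in\mathcal F$ and $B_{y_0,b}\in\mathcal G$ pass through a given point of $S'$. The univariate polynomials
$$R(x_0,y,a_0+a_1y^2)\hspace{0.4cm}\text{and}\hspace{0.4cm}R(x,y_0,b_0+b_1x^2+xy_0)$$
have degree at most $D$ and more than $D$ roots, so they are zero. Differentiating them formally, in characteristic two, we see that $\partial_yR$ vanishes on the first curve and that $\partial_xR+y\,\partial_zR$ vanishes on the second. Thus both polynomials vanish on $S'$. All their monomials have smaller weight than $R$, so by minimality
$$\partial_yR=0\hspace{0.4cm}\text{and}\hspace{0.4cm}\partial_xR+y\,\partial_zR=0\hspace{0.4cm}\text{in }\F_q[x,y,z].$$
Applying $\partial_y$ to the second identity and using the first, we get $\partial_zR=0$, and then $\partial_xR=0$. Hence all the exponents in $R$ are even. Since every element of $\F_q$ is a square, $R=R_1^2$ for a polynomial $R_1$, which also vanishes on $S'$. As $S'$ is non-empty, $R$ is not constant, so $R_1$ has smaller weight than $R$. This contradiction proves the claim.

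By the claim, the monomials of weight at most $D$ are linearly independent as functions on $S'$. Their number is at least $D^3/12$, because the unit cubes based at their exponents cover the simplex $\{(i,j,k)\in\R_+^3:i+j+2k\leq D\}$, which has this volume. Therefore $|S|\geq D^3/12$. Letting $D$ tend to $|S|/n$, we get $|S|^2\leq12n^3$.
\end{proof}

A deterministic strategy chooses $q$ curves of each kind, so $\val(W_q)\leq10/\sqrt q$. On the other hand, random outputs only win with probability $1/q$. This leaves room to merge the outputs in groups of size $q^{1/4}$, which we do next.

\begin{proof}[Proof of Proposition \ref{prop: game}]
Let $L=q^{1/4}$ and $K_0=q^{7/4}$. For each $x$, arrange the $q^2$ curves $A_{x,a}$ in an array with $L$ rows and $K_0$ columns, and permute each row uniformly at random. Let $\mathcal F_{x,i}$ be the set of curves in column $i$. Define $\mathcal G_{y,j}$ from the curves $B_{y,b}$ in the same way. All the permutations are independent.

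In the game $V$, the outputs $i,j\in[K_0]$ win on the inputs $x,y$ if $U(\mathcal F_{x,i})$ and $U(\mathcal G_{y,j})$ meet. This game is perfect, since the players can follow the strategy of Lemma \ref{lemma: perfect} and report the columns of their curves. For functions $\sigma,\pi:\F_q\to[K_0]$, put $\mathcal F_\sigma=\bigcup_x\mathcal F_{x,\sigma(x)}$ and $\mathcal G_\pi=\bigcup_y\mathcal G_{y,\pi(y)}$. The deterministic strategy $(\sigma,\pi)$ wins on at most $|U(\mathcal F_\sigma)\cap U(\mathcal G_\pi)|$ pairs of inputs.

Fix $\sigma$, a set $S\subset\F_q^3$ and a number $T>0$. We claim that, with probability at least $1-e^{-T}$, there is a subfamily $\mathcal F'\subset\mathcal F_\sigma$ such that
\begin{align}\label{sampling}
|\mathcal F'|\leq3T\hspace{0.4cm}\text{and}\hspace{0.4cm}|U(\mathcal F_\sigma)\cap S|\leq|U(\mathcal F')\cap S|+3L|S|/q.
\end{align}
Indeed, assume that $S$ is non-empty. The family $\mathcal F_\sigma$ consists of $qL$ independent random curves, and each $A$-curve belongs to it with probability $1/K_0$. Hence
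$$\mu:=\E\sum_{\gamma\in\mathcal F_\sigma}|\gamma\cap S|=\frac{q|S|}{K_0}=\frac{L|S|}q.$$
The independent variables $\zeta_\gamma=\min\{1,T|\gamma\cap S|/\mu\}$ have total expectation at most $T$. Since $e^\zeta\leq1+2\zeta$ on $[0,1]$, we have $\E\exp(\sum_\gamma\zeta_\gamma)\leq e^{2T}$. So $\sum_\gamma\zeta_\gamma\leq3T$ with probability at least $1-e^{-T}$. In that case $\mathcal F'=\{\gamma:\zeta_\gamma=1\}$ has at most $3T$ elements, and the other curves cover at most $3\mu$ points of $S$. This proves the claim. The same statement holds for $\mathcal G_\pi$.

We use it twice. First, condition on Bob's permutations and take $T_1=5q\log q$. Apply the claim with $T=T_1$ to every $\sigma$ and every set $S=U(\mathcal G_\pi)$. These sets have at most $q^2L$ points, and there are at most $q^{4q}$ pairs $(\sigma,\pi)$. The probability of some failure is at most $q^{-q}$.

Second, take $T_2=13T_1\log q$. Apply the claim for Bob with $T=T_2$ to every $\pi$ and every set $S=U(\mathcal F')$, where $\mathcal F'$ is any family of at most $3T_1$ $A$-curves. These sets have at most $3T_1q$ points. There are at most $q^{2q}(q^3+1)^{3T_1}\leq q^{2q+12T_1}$ choices, so the probability of some failure is at most $q^{2q-T_1}\leq q^{-q}$.

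Fix permutations for which there is no failure. For every $\sigma$ and $\pi$ we then find families $\mathcal F'$ and $\mathcal G'$, with $|\mathcal F'|\leq3T_1$ and $|\mathcal G'|\leq3T_2$, such that
\begin{align*}
|U(\mathcal F_\sigma)\cap U(\mathcal G_\pi)|&\leq|U(\mathcal F')\cap U(\mathcal G_\pi)|+3qL^2\\
&\leq|U(\mathcal F')\cap U(\mathcal G')|+9T_1L+3qL^2\\
&\leq\sqrt{12}\,(3T_1+3T_2)^{3/2}+9T_1L+3qL^2\leq Cq^{3/2}\log^3q.
\end{align*}
The third inequality is Lemma \ref{lemma: incidence}. Dividing by $q^2$ finishes the proof.
\end{proof}

\section{Lower bounds}\label{Sec: Lower}

We now turn a perfect uniform game into a Bell inequality with signed coefficients. Roughly speaking, a game with classical winning probability $\omega$ raises the violation from $\sqrt N$ to $\sqrt{N/\omega}$.

\begin{proposition}\label{prop: amplification}
Let $V$ be a perfect uniform game with $N$ inputs and $K_0$ outputs, and let $\omega=\val(V)$. Let $d\geq2$ be a power of two, $K=K_0d$ and $\ell=\log(4NK)$. Then
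$$\LVQ(N,K)\geq c\,\min\Big\{\frac N{d\,\ell},\ \frac d{\omega\,\ell^2}\Big\}.$$
\end{proposition}

We will use the Hadamard bases of the quantum strategy for the Khot--Vishnoi game \cite{BRSW}. When $V$ is trivial, our tensor is a sampled version of the degree-two Fourier component of that game. The idea of truncating the Khot--Vishnoi game to low rank and sampling its inputs is due to \cite{JOP}.

\begin{proof}
Let $w_1,\dots,w_d\in\{-1,1\}^d$ be the rows of a Hadamard matrix. Choose independent uniform vectors $g_x,g'_y\in\{-1,1\}^d$, for $x,y\in[N]$, and put $u_x^k=g_x\circ w_k$ and $v_y^l=g'_y\circ w_l$. Each of these vectors is uniformly distributed, and $(u_x^k/\sqrt d)_k$ and $(v_y^l/\sqrt d)_l$ are orthonormal bases.

For $u\in\{-1,1\}^d$ let $\phi(u)=(u_su_t)_{s<t}\in\R^{d(d-1)/2}$. Then
\begin{align}\label{phi}
\langle u,v\rangle^2=d+2\langle\phi(u),\phi(v)\rangle.
\end{align}
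If $u$ is uniform, the coordinates of $\phi(u)$ are centered and orthonormal in $L_2$. We consider the tensor with outputs in $[K_0]\times[d]$ given by
$$M_{x,y}^{(a,k),(b,l)}=V_{x,y}^{a,b}\,\langle\phi(u_x^k),\phi(v_y^l)\rangle.$$

\

\textbf{Classical value of $M$:}

A \emph{signed assignment} is a partial assignment together with a sign for each input in its domain. It gives each $x\in X$ an output $(a(x),k(x))$ and a sign $\varepsilon_x$, and each $y\in Y$ an output $(b(y),l(y))$ and a sign $\delta_y$. There are at most $(4NK)^m=e^{m\ell}$ signed assignments of size $m$.

To a signed assignment we attach a bipartite graph on the disjoint union of $X$ and $Y$, in which $x\sim y$ if $V_{x,y}^{a(x),b(y)}=1$. This graph does not depend on the random vectors. We also attach to the vertices the vectors $\phi_x=\varepsilon_x\phi(u_x^{k(x)})$ and $\phi_y=\delta_y\phi(v_y^{l(y)})$, which are independent. For a vertex $i$ on either side, let $h_i=\sum_{j\sim i}\phi_j$.

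Let $\Omega$ be the event that every signed assignment, of every size $m\geq1$, satisfies
\begin{align}
\Big\|\sum_i\phi_i\Big\|&\leq12d^2+48m\ell,\label{event1}\\
\sum_i\frac{|\langle\phi_i,h_i\rangle|}{\|h_i\|}&\leq48m\ell.\label{event2}
\end{align}
Here the norms are Euclidean, the sums run over all the vertices, and terms with $h_i=0$ are read as zero.

Fix a signed assignment of size $m$. The unit sphere of $\R^{d(d-1)/2}$ has a $1/2$-net with at most $5^{d^2/2}\leq e^{d^2}$ points, and the norm of any vector is at most twice its largest inner product with a point of the net. For each point $\theta$ of the net, apply Lemma \ref{lemma: chaos} to the variables $\langle\phi_i,\theta\rangle$ with $T=d^2+3m\ell$. Since $\ell\geq1$, it follows that (\ref{event1}) fails with probability at most $e^{-3m\ell}$.

Next, condition on the vectors $g'_y$. This fixes $h_x$ for every $x\in X$. By Lemma \ref{lemma: chaos} with $T=3m\ell$, the terms of (\ref{event2}) indexed by $X$ add up to more than $24m\ell$ with probability at most $e^{-3m\ell}$. The same holds for the terms indexed by $Y$, by conditioning on the vectors $g_x$. The union bound now gives
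\begin{align}\label{failure}
\mathbb P[\Omega^c]\leq\sum_{m\geq1}3e^{m\ell}e^{-3m\ell}\leq4e^{-2\ell}\leq\frac1{2d}.
\end{align}

Assume that $\Omega$ holds, and consider the value $Z=\sum_{x\sim y}\langle\phi_x,\phi_y\rangle$ of a signed assignment of positive size. By (\ref{event2}), some vertex $i$ satisfies $|\langle\phi_i,h_i\rangle|\leq48\ell\|h_i\|$. Applying (\ref{event1}) to the restriction of the assignment to the neighbours of $i$, we obtain
$$|\langle\phi_i,h_i\rangle|\leq48\ell\big(12d^2+48\ell\deg(i)\big).$$
Deleting $i$ changes $Z$ by $\langle\phi_i,h_i\rangle$, removes $\deg(i)$ edges, and leaves another signed assignment. We repeat this until no vertex remains. At the start there are at most $2N$ vertices and, by the definition of $\omega$, at most $\omega N^2$ edges. In view of (\ref{eps norm}), we conclude that on $\Omega$
\begin{align}\label{classical bound}
\wL(M)\leq\|M\|_\epsilon\leq48\ell\big(24Nd^2+48\ell\,\omega N^2\big).
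\end{align}

\

\textbf{Quantum value of $M$:}

Let $P_0\in\mathcal Q$ win $V$ with probability one. The players obtain $a$ and $b$ from $P_0$. They obtain $k$ and $l$ by measuring an additional maximally entangled state, of local dimension $d$, in the bases above. The resulting quantum distribution is
$$P\big((a,k),(b,l)|x,y\big)=P_0(a,b|x,y)\,\frac{\langle u_x^k,v_y^l\rangle^2}{d^3}.$$
Since $\sum_{a,b}V_{x,y}^{a,b}P_0(a,b|x,y)=1$ for all $x$ and $y$,
$$\langle M,P\rangle=\frac1{d^3}\sum_{x,y,k,l}\langle\phi(u_x^k),\phi(v_y^l)\rangle\,\langle u_x^k,v_y^l\rangle^2.$$
The variable $\langle\phi(u_x^k),\phi(v_y^l)\rangle$ has mean zero and variance $d(d-1)/2$. By (\ref{phi}), each term of the sum has mean $d(d-1)$, so $\E\langle M,P\rangle=N^2(d-1)$. Moreover, $\langle M,P\rangle\leq N^2d^2/2$ always, since no entry of $M$ exceeds $d^2/2$. By (\ref{failure}),
$$\E\big[\langle M,P\rangle\mathbf 1_\Omega\big]\geq N^2(d-1)-\frac{N^2d}4\geq\frac{N^2d}4.$$
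Hence there is a choice of the vectors for which $\Omega$ holds and $\wQ(M)\geq N^2d/4$. For this choice $\wL(M)\neq0$, by Lemma \ref{lemma: eps}, and the proposition follows from (\ref{classical bound}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: lower}]
Suppose first that $K\leq\sqrt N$. Apply Proposition \ref{prop: amplification} to the game with $K^2$ inputs and one output which is always won, taking for $d$ the largest power of two not exceeding $K$. By monotonicity, $\LVQ(N,K)\geq cK/\log^2K$.

Suppose now that $\sqrt N\leq K\leq N^2$. Since $\LVQ\geq1$, we may assume that $N\geq16$. Put
$$q_0=(K^2/N)^{1/3}\hspace{0.4cm}\text{and}\hspace{0.4cm}d_0=N^{7/12}K^{-1/6}.$$
Then $1\leq q_0\leq N$ and $d_0\geq N^{1/4}\geq2$, and
$$q_0^{7/4}d_0=K,\qquad\frac N{d_0}=d_0\sqrt{q_0}=N^{5/12}K^{1/6}.$$
Let $q$ be the largest power of $16$ not exceeding $q_0$, and let $d$ be the largest power of two not exceeding $d_0$. There is a perfect uniform game with $q$ inputs, $q^{7/4}$ outputs and classical winning probability
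$$\omega\leq C\,\frac{\log^3N}{\sqrt{q_0}}.$$
For $q\geq16$ this is Proposition \ref{prop: game}, and for $q=1$ we take the game which is always won.

Replace each input by $\lfloor N/q\rfloor$ copies. The new game has $N'$ inputs, with $N/2\leq N'\leq N$, and it is still perfect. Its classical winning probability is still $\omega$, because players of the old game can choose copies of their inputs at random. Since $q^{7/4}d\leq K$ and $\log(4NK)\leq4\log N$, Proposition \ref{prop: amplification} and monotonicity give
$$\LVQ(N,K)\geq c\,\min\Big\{\frac N{d_0\log N},\ \frac{d_0\sqrt{q_0}}{\log^5N}\Big\}=c\,\frac{N^{5/12}K^{1/6}}{\log^5N}.$$
\end{proof}

\begin{remark}
By Proposition \ref{prop: squares}, every perfect uniform game with $K_0$ outputs has classical winning probability $\omega\geq1/(4\sqrt{K_0})$. For $N=K=n$, the minimum in Proposition \ref{prop: amplification} is therefore at most $\min\{n/d,4\sqrt{nd}\}=O(n^{2/3})$. Thus better games could raise the exponent $7/12$ at most to $2/3$. Closing the gap with Theorem \ref{thm: upper} requires either a stronger upper bound or a different construction.
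\end{remark}

\end{document}
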